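\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}

\title{Nearly Tight Bounds for $(1+\eps,\beta)$-Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the least $\beta$ for which every graph has a $(1+\eps,\beta)$-spanner with $O_{\eps,k}(n^{1+1/k})$ edges. For fixed $\eps$, the published bounds were $\Omega(k)$ and $k^{O(\log\log k)}$. We show that $\beta$ is polynomial in $k$, with exponent $\log_2(1/\eps)$ up to an additive $\log_2\log_2(1/\eps)+O(1)$. The main result is the lower bound. It is unconditional, holds in unweighted graphs, and extends to emulators, hopsets and arbitrary data structures. The upper bound holds in weighted graphs, with local error.
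\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ vertices and positive edge weights. A spanner of $G$ is a sparse subgraph whose distances are close to those of $G$. With $O(n^{1+1/k})$ edges one can guarantee multiplicative stretch $2k-1$ \cite{ADD}, and graphs of high girth show that stretch $\Omega(k)$ is necessary. This obstruction concerns adjacent vertices. Elkin and Peleg \cite{EP} discovered that, at about the same size, distant pairs can be preserved within a factor of $1+\eps$.

We write $W_{\max}(X)$ for the largest edge weight of a graph or path $X$. All logarithms are to base $2$.

\begin{definition}[Spanners, emulators and hopsets]
A weighted graph $H$ on $V$ is an \emph{$(\alpha,\beta)$-emulator} of $G$ if for all $u,v\in V$,
\[
\dist_G(u,v)\le \dist_H(u,v)\le \alpha\cdot\dist_G(u,v)+\beta\cdot W_{\max}(G).
\]
It is an \emph{$(\alpha,\beta)$-spanner} if it is also a subgraph of $G$. The guarantee is \emph{local} if $W_{\max}(G)$ can be replaced by $W_{\max}(P)$ for every shortest $u$--$v$ path $P$. We call $H$ an \emph{$(\alpha,\beta)$-hopset} if $\dist_H\ge\dist_G$ and every connected pair $u,v$ is joined in $G\cup H$ by a path with at most $\beta$ edges and length at most $\alpha\cdot\dist_G(u,v)$.
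\end{definition}

\paragraph*{Known upper bounds.}
The spanners of \cite{EP} and the emulators of Thorup and Zwick \cite{TZ} have $\alpha=1+\eps$ and $\beta=O(\log k/\eps)^{\log k}$. Hopsets were introduced by Cohen \cite{Cohen}, and the same bound was obtained for them in \cite{EN,HP}. Elkin, Gitlitz and Neiman \cite{EGN} constructed local spanners of weighted graphs with $\beta=(\log k/\eps)^{O(\log k)}$. For fixed $\eps$, all of these bounds are $k^{\Theta(\log\log k)}$. Polynomial bounds were known for larger stretch, such as $\alpha=3+\eps$ \cite{BP}.

\paragraph*{Known lower bounds, and where they stop.}
Extending \cite{AB}, Abboud, Bodwin and Pettie \cite{ABP} proved $\beta=\Omega(1/(\eps\log k))^{\log k-O(1)}$ for spanners and emulators, and an analogous bound for hopsets. This determines the dependence on $\eps$ when $k$ is fixed. When $\eps$ is fixed, it stops growing once $\log k$ is about $1/\eps$. What remains is $\beta=\Omega(k)$, from high-girth graphs or Woodruff's construction \cite{Woodruff}; see \cite{NS} for hopsets. Chechik and Lifshitz \cite{CL} recently pointed out that the known lower bounds leave even $(1+\eps,O_\eps(k))$-spanners possible. Separately, Tzalik \cite{Tzalik} asked whether weighted graphs admit $(\alpha,\beta)$-spanners as good as those of unweighted graphs. This leads to the following question.

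\begin{question}
For fixed $\eps$, how does the optimal $\beta$ grow with $k$? Does the answer depend on whether the graph is weighted?
\end{question}

Our main result is the following lower bound.

\begin{theorem}\label{thm:lower}
Fix $0<\eps\le 2^{-8}$, an integer $k\ge2$ and a constant $C$. For all large $n$ there is an unweighted $n$-vertex graph on which every $(1+\eps,\beta)$-spanner, emulator or hopset with at most $Cn^{1+1/k}$ edges has
\[
\beta\ \ge\ \eps^3\left(\frac{1}{18\,\eps\log(1/\eps)}\right)^{\log k}\ \ge\ \eps^3\, k^{\log(1/\eps)-\log\log(1/\eps)-5}.
\]
The same bound holds for any data structure that stores every unweighted $n$-vertex graph in $Cn^{1+1/k}$ bits and reports each distance $d$ as a number in $[d,(1+\eps)d+\beta]$.
\end{theorem}

To show that this is nearly tight, we sharpen the analysis of the Thorup--Zwick emulator.

\begin{theorem}\label{thm:upper}
There is an absolute constant $c$ such that the following holds for $0<\eps\le1$, integers $k\ge2$ and $h=\lfloor\log k\rfloor$. Every weighted graph has
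\begin{enumerate}
\item a local $(1+\eps,O((c/\eps)^{h-1}))$-emulator with $O(hn^{1+1/k})$ edges;
\item a $(1+\eps,O((c/\eps)^{h}))$-hopset with $O(hn^{1+1/k})$ edges;
\item a local $(1+\eps,O((c/\eps)^{h-1}))$-spanner with $O_{\eps,k}(n^{1+1/k})$ edges.
\end{enumerate}
\end{theorem}

For fixed $\eps$ and growing $k$, the bounds compare as follows.
\begin{center}
\begin{tabular}{lll}
\toprule
 & Lower bound on $\beta$ & Upper bound on $\beta$\\
\midrule
Earlier work & $\Omega(k)$ & $k^{O(\log\log k)}$\\
This paper & $\Omega_\eps\big(k^{\log(1/\eps)-\log\log(1/\eps)-5}\big)$ & $O\big(k^{\log(1/\eps)+O(1)}\big)$\\
\bottomrule
\end{tabular}
\end{center}
Thus the exponent is $(1+o(1))\log(1/\eps)$ as $\eps\to0$, for all three objects, with or without weights. We do not determine its second-order term. The same picture holds at near-linear size.

\begin{corollary}\label{cor:linear}
Fix $0<\eps\le2^{-8}$. In unweighted graphs, the least $\beta$ attainable by $(1+\eps,\beta)$-spanners, emulators or hopsets with $n\log^{O(1)}n$ edges satisfies, for large $n$,
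\[
(\log n)^{\log(1/\eps)-\log\log(1/\eps)-5}\ \le\ \beta\ \le\ (\log n)^{\log(1/\eps)+O(1)}.
\]
\end{corollary}

\paragraph*{Conceptual contribution.}
Lower bounds of this kind use a dense layered graph made of edge-disjoint paths that are expensive to bypass. We obtain the two properties separately. We first build a graph in which the relative cost of a bypass does not deteriorate with the depth of the recursion, but in which only a Cantor set of layers is dense. We then take a product of translates of this graph. The product is dense in every layer, and it inherits the cost of a bypass from its factors with no loss in their number.

\paragraph*{Comparison to \cite{ABP} and \cite{Woodruff}.}
Our recursive step is a version of the one in \cite{AB,ABP}, and like theirs it relies on Behrend's convexity argument \cite{Behrend}. With no recursive steps, our product is essentially Woodruff's graph. The new ingredients are the private corridors, a notion of rigidity that survives both recursion and products, and the use of translates to fill the corridors. In the upper bound, the construction and the jumps between pivots are those of \cite{TZ,HP,EGN}. What we add is the choice of block lengths and an averaging argument over scales.

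\section{Technical Overview}

\subsection{What a hard graph looks like}

We want a graph with layers $0,\dots,D$ whose edges are partitioned into far more than $n^{1+1/k}$ \emph{critical paths}, each running from the first layer to the last. A walk that joins the ends of a critical path and avoids its edges should have length at least $(1+2\eps)D$. A sparse spanner misses some critical path entirely, so $\beta\ge\eps D$. The task is to make $D$ large in terms of $k$.

\subsection{Building the graph}

The step of \cite{AB,ABP} places $\ell$ stages of a smaller construction in series. It multiplies the length by about $\ell$ and only doubles $k$. By convexity, a walk that passes once from each stage to the next cannot leave its critical path between stages. Moving back and forth between stages defeats convexity, so such moves must be made expensive.

\paragraph*{Attempt 1 (unsuccessful): shared connectors.}
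In \cite{ABP}, stages are joined by long paths, each shared by many critical paths. These connectors are few, so a spanner can keep all of them. They add to the length of a critical path and not to its error. After $h$ levels the relative error is about $1/(h\ell)$, which forces $\ell\le1/(\eps h)$. This is the source of the $\log k$ in the denominator.

\paragraph*{Attempt 2 (unsuccessful): private corridors.}
Give every critical path its own corridor between consecutive stages. Let the stages occupy a fraction $\ell/q$ of each level, so that $D=q^h$. Corridors now have to be bypassed too, and the relative error is about $1/\ell-1/q$ for every $h$. However, a corridor layer has one vertex per critical path, so the graph is sparse. The only dense layers are those whose base-$q$ digits are all smaller than $\ell$.

\paragraph*{Attempt 3 (successful): filling the corridors with translates.}
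Take a product of translates of this graph whose dense layers together cover $0,\dots,D$. Every layer of the product is dense. The dense layers of one factor form a fraction $(\ell/q)^h$ of all layers, so the product multiplies $k$ by about $(q/\ell)^h$. We obtain
\[
k\approx(2q/\ell)^h,\qquad D=q^h,\qquad \eps\approx 1/\ell-1/q.
\]
The choice $1-\ell/q\approx1/\log(1/\eps)$ gives Theorem~\ref{thm:lower}.

A walk may leave its critical path in different factors at different places, and we cannot afford to add up one bound per factor. We therefore prove a pointwise statement: every place where the walk is on a wrong path lies in an interval in which it backtracks often. This statement passes to products unchanged.

\subsection{The upper bound}

The usual analysis of \cite{TZ} fixes radii $r_i$ growing by a factor $\lambda$ and pays relative error $O(1/\lambda)$ at each of $h$ levels. We observe that a point of the path pays much at level $i$ only if its distance to the next level of centers is close to $r_{i+1}$. Multiplying all radii by a random power of two in $[1,2^h)$ makes this happen at $O(1)$ levels on average.

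\section{The Construction}

\subsection{Path systems and rigidity}

\begin{definition}[Path system]
A \emph{path system} consists of a finite set $\Omega$ of \emph{labels} and an equivalence relation $\sim_t$ on $\Omega$ for each $t\in\Z$. Layer $t$ of its graph has one vertex for each class of $\sim_t$. For each $t$ and $\omega\in\Omega$, an edge labelled $\omega$ joins the class of $\omega$ in layer $t$ to its class in layer $t+1$. We say that this edge lies in \emph{gap} $t$. Layer $t$ is \emph{idle} if $\sim_t$ is equality.
\end{definition}

For now the graph may have parallel edges. The edges labelled $\omega$ form a two-way infinite path $P_\omega$, which we direct from left to right. A walk can change its label at layer $t$ only within a class of $\sim_t$.

\begin{definition}[Routes]
An \emph{$\omega$-route} is obtained from $P_\omega$ by replacing a finite subpath with a finite walk that has the same ends. A route crosses each gap an odd number of times. A gap is \emph{clean} if it is crossed exactly once, and \emph{dirty} otherwise. A clean gap is \emph{wrong} if it is crossed on a label other than $\omega$.
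\end{definition}

\begin{definition}[Rigidity]
A path system is \emph{$\eta$-rigid} if, for every route, every wrong gap lies in a finite interval $J$ of gaps of which at least $\eta|J|$ are dirty.
\end{definition}

The \emph{translate} of a system by $s$ uses the relation $\sim_{t-s}$ at layer $t$. The \emph{product} of finitely many systems has tuples as labels, and two tuples are equivalent at layer $t$ if they are equivalent in every coordinate.

\begin{lemma}\label{lem:product}
Translates and products of $\eta$-rigid systems are $\eta$-rigid.
\end{lemma}

\begin{proof}
This is immediate for translates. A route in a product projects to a route in each factor, with the same clean and dirty gaps. A wrong gap is wrong in some factor, and that factor supplies the interval $J$.
\end{proof}

\subsection{The hierarchy}

Fix integers $q>\ell\ge2$ and $\Delta\ge\ell$, and put
\[
\eta=\frac{q-\ell}{q(\ell-1)}<1,\qquad
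A_j=\Big\{\sum_{i=0}^{j-1}a_iq^i: a_i\in\{0,\dots,\ell-1\}\Big\},\qquad
w_j=\max A_j=(\ell-1)\frac{q^j-1}{q-1}.
\]
Thus $A_0=\{0\}$, $|A_j|=\ell^j$ and $w_j<q^j$. We use the following form of Behrend's construction \cite{Behrend}.

\begin{lemma}\label{lem:behrend}
For every set $\Omega$ of size $N\ge\ell$ there are a finite abelian group $Z$ with $\log|Z|\le\log N+14\sqrt{\log N\log\ell}$ and a map $v:\Omega\to Z$ such that
\[
v(\omega_1)+\dots+v(\omega_{\ell-1})=(\ell-1)v(\omega)\quad\Longrightarrow\quad \omega_1=\dots=\omega_{\ell-1}=\omega .
\]
\end{lemma}

\begin{proof}
Let $p=\lceil\sqrt{\log N/\log\ell}\rceil$ and $R=\lceil N^{1/p}\rceil$. Identify $\Omega$ with a subset of $\{0,\dots,R-1\}^p$, and let
\[
v(\omega)=(\omega,\|\omega\|^2)\in Z:=(\Z/\ell R\Z)^p\times \Z/\ell pR^2\Z.
\]
A sum of $\ell-1$ values does not wrap around in any coordinate, so the equation holds over the integers. It then gives $\sum_a\|\omega_a-\omega\|^2=0$. Finally, $|Z|=p\,\ell^{p+1}R^{p+2}$ and $R\le2N^{1/p}$, so
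\[
\log|Z|\le\log N+\tfrac2p\log N+6p\log\ell\le\log N+14\sqrt{\log N\log\ell}.\qedhere
\]
\end{proof}

We define systems $\cS_j$ with label sets $\Omega_j$. The system $\cS_0$ has $\Delta$ labels. They are all equivalent at layer $0$, and every other layer is idle.

Given $\cS_j$, apply Lemma~\ref{lem:behrend} to $\Omega_j$ and let $\Omega_{j+1}=\Omega_j\times Z$. For $0\le a<\ell$, \emph{stage $a$} consists of the layers $aq^j+t$ with $0\le t\le w_j$. At such a layer,
\begin{equation}\label{eq:step}
(\omega,z)\sim_{aq^j+t}(\omega',z')\quad\Longleftrightarrow\quad
\omega\sim_t\omega'\text{ in }\cS_j\ \text{ and }\ z+a\,v(\omega)=z'+a\,v(\omega').
\end{equation}
All layers outside the stages are idle.

\begin{observation}\label{obs:size}
In $\cS_j$, every class at a layer in $A_j$ has size $\Delta$, and all other layers are idle. Moreover,
\[
\log|\Omega_j|\le2^j\big(\sqrt{\log\Delta}+12\sqrt{\log\ell}\big)^2 .
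\]
\end{observation}

\begin{proof}
For fixed $(\omega,z)$ in \eqref{eq:step}, the choice of $\omega'$ determines $z'$. So class sizes are inherited from $\cS_j$, and the first assertion follows by induction. For $x_j=\log|\Omega_j|$ we have $x_{j+1}\le2x_j+14\sqrt{x_j\log\ell}$, and hence $\sqrt{x_{j+1}}\le\sqrt2\,(\sqrt{x_j}+3.5\sqrt{\log\ell})$. The bound follows from $3.5\sum_{i\ge0}2^{-i/2}<12$.
\end{proof}

\subsection{The hard graph}\label{sec:graph}

Let $h\ge0$ and $D=q^h$. Suppose that $s_1,\dots,s_M$ are integers such that every $t\in\{0,\dots,D\}$ lies in $A_h+s_i$ for at least $\mu\ge1$ indices $i$. Take the product of the translates of $\cS_h$ by $s_1,\dots,s_M$, and let $G_0$ be the part of its graph in layers $0,\dots,D$.

The edges of $G_0$ are partitioned into a family $\cP_0$ of $|\Omega_h|^M$ \emph{critical paths}, one per label. The ends of each are at distance $D$. In each of the layers $0,\dots,D$, every class has size at least $\Delta^\mu$. So the number $n_0$ of vertices of $G_0$ satisfies
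\begin{equation}\label{eq:density}
n_0\le(D+1)\,|\cP_0|/\Delta^\mu .
\end{equation}
The property we need is the following.

\begin{theorem}\label{thm:detour}
Let $P$ be a critical path. Every walk in $G_0$ that joins the ends of $P$ and misses $x$ edges of $P$ has length at least $D+\eta x$.
\end{theorem}

In particular $G_0$ is simple, since a parallel edge would give a walk of length $D$ with $x=1$.

\section{The Analysis}

\subsection{Rigidity of the hierarchy}

\begin{lemma}\label{lem:rigid}
Every $\cS_j$ is $\eta$-rigid.
\end{lemma}

\begin{proof}
The graph of $\cS_0$ is a tree. An $\omega$-route therefore uses every edge of $P_\omega$, and has no wrong gaps.

Assume that $\cS_j$ is $\eta$-rigid, and let $Q$ be an $(\omega,z)$-route in $\cS_{j+1}$. All layers outside $[0,w_{j+1}]$ are idle. So an edge of $P_{(\omega,z)}$ in a gap outside $J_0=\{0,\dots,w_{j+1}-1\}$ is a bridge separating the two tails of that path, and $Q$ must use it. Hence all wrong gaps lie in $J_0$.

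For $1\le a<\ell$, let \emph{corridor $a$} be the set of gaps between the last layer of stage $a-1$ and the first layer of stage $a$. Its size is
\[
q^j-w_j\ \ge\ q^j\,\frac{q-\ell}{q-1}\ =\ \eta\,\frac{(\ell-1)q^{j+1}}{q-1}\ \ge\ \eta|J_0| .
\]
If all gaps of some corridor are dirty, then $J_0$ serves as the interval for every wrong gap, and we are done.

Otherwise, choose a clean gap $g_a$ in corridor $a$ for each $1\le a<\ell$. Also choose clean gaps $g_0<0$ and $g_\ell\ge w_{j+1}$. Let $(\omega_a,z_a)$ be the label on which $Q$ crosses $g_a$. Then $(\omega_0,z_0)=(\omega_\ell,z_\ell)=(\omega,z)$.

Since these gaps are clean, $Q$ crosses them in order, from left to right. For $0\le a<\ell$, let $Q_a$ be the part of $Q$ from its crossing of $g_a$ to its crossing of $g_{a+1}$, inclusive. The interior of $Q_a$ stays between these two gaps, where the only layers that are not idle belong to stage $a$. By \eqref{eq:step},
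\begin{equation}\label{eq:invariant}
z'+a\,v(\omega')\ \text{ takes the same value on all labels $(\omega',z')$ used by $Q_a$.}
\end{equation}
In particular $z_{a+1}-z_a+a\,(v(\omega_{a+1})-v(\omega_a))=0$. Summing over $0\le a<\ell$ gives
\[
(\ell-1)\,v(\omega)=\sum_{a=1}^{\ell-1}v(\omega_a).
\]
By Lemma~\ref{lem:behrend}, every $\omega_a$ equals $\omega$. By \eqref{eq:invariant}, every $z_a$ then equals $z$.

Now let $t$ be a wrong gap. It lies strictly between $g_a$ and $g_{a+1}$ for some $a$. Delete the second coordinate of every label in $Q_a$, and translate by $-aq^j$. By \eqref{eq:step}, the result is a walk in the graph of $\cS_j$. Its first and last edges are labelled $\omega$, so prolonging it along $P_\omega$ gives an $\omega$-route $Q'$. Every dirty gap of $Q'$ is the translate of a dirty gap of $Q$.

The route $Q$ crosses $t$ on a label $(\omega',z')\ne(\omega,z)$. By \eqref{eq:invariant}, $\omega'=\omega$ would force $z'=z$, so $\omega'\ne\omega$. Thus $t-aq^j$ is a wrong gap of $Q'$. The induction hypothesis gives an interval around it, and translating this interval back gives the required interval for $Q$.
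\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detour}]
The product defining $G_0$ is $\eta$-rigid by Lemmas~\ref{lem:product} and~\ref{lem:rigid}. Prolong the given walk along the label of $P$ to obtain a route, and let $U$ be its number of dirty gaps. Each dirty gap is crossed at least three times, so the walk has length at least $D+2U$.

A gap in which the walk misses the edge of $P$ is either dirty or wrong. In both cases it lies in an interval $J$ with at least $\eta|J|$ dirty gaps; for a dirty gap, take the gap itself. Choose a minimal subfamily of these intervals with the same union. In a minimal family of intervals, no point is covered three times. Therefore
\[
\eta x\le\sum_J\eta|J|\le2U.\qedhere
\]
\end{proof}

\subsection{From long detours to lower bounds}

For $n\ge n_0$, let $G$ consist of $\lfloor n/n_0\rfloor$ disjoint copies of $G_0$, padded with isolated vertices to have $n$ vertices. Let $\cP$ be the family of all critical paths in $G$. By \eqref{eq:density},
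\begin{equation}\label{eq:paths}
|\cP|\ge\frac{n\Delta^\mu}{2(D+1)} .
\end{equation}

\begin{lemma}\label{lem:consequence}
Let $0<\eps<\eta$ and $\beta<(\eta-\eps)D$. Every $(1+\eps,\beta)$-spanner, emulator or hopset of $G$ has at least $|\cP|/(2D)$ edges. Every data structure with this stretch uses at least $|\cP|-1$ bits on some subgraph of $G$.
\end{lemma}

\begin{proof}
Suppose that $H$ has fewer than $|\cP|/(2D)$ edges. For each edge of $H$ whose ends are at distance at most $2D$ in $G$, fix a shortest path of $G$ between them, and call it the \emph{expansion} of the edge. The expansions contain fewer than $|\cP|$ edges in total. Since critical paths are edge-disjoint, some $P\in\cP$ shares no edge with any expansion.

If $H$ is a spanner or an emulator, it joins the ends of $P$ by a path of length less than $(1+\eta)D\le2D$. Expanding its edges gives a walk in $G$ that is no longer and misses all $D$ edges of $P$. This contradicts Theorem~\ref{thm:detour}.

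If $H$ is a hopset, take a path in $G\cup H$ between the ends of $P$, with at most $\beta$ edges and length at most $(1+\eps)D$. Expand its edges from $H$. By Theorem~\ref{thm:detour}, the resulting walk uses at least $(1-\eps/\eta)D$ edges of $P$. None of them comes from an expansion. So $\beta\ge(1-\eps/\eta)D\ge(\eta-\eps)D$, a contradiction.

Finally, for $\cP'\subseteq\cP$ consider the spanning subgraph formed by the paths in $\cP'$. The ends of $P\in\cP$ are at distance $D$ if $P\in\cP'$, and at distance at least $(1+\eta)D$ otherwise. The answers of the data structure thus determine $\cP'$, so it needs $2^{|\cP|}$ distinct encodings.
\end{proof}

\subsection{Choosing the parameters}

Put
\[
\gamma=\frac{\log q}{\log(2q/\ell)} .
\]

\begin{theorem}\label{thm:general}
Fix $q>\ell\ge2$ and $0<\eps<\eta$. The following bounds hold for $(1+\eps,\beta)$-spanners, emulators, hopsets and data structures, in the worst case over unweighted $n$-vertex graphs, as $n\to\infty$.
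\begin{enumerate}
\item For fixed $k\ge2$, size $O(n^{1+1/k})$ requires $\beta\ge(\eta-\eps)\,q^{-1}(k/2)^\gamma$.
\item Size $n\log^{O(1)}n$ requires $\beta\ge(\log n)^{\gamma-o(1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $h$ be the largest integer with $2(2q/\ell)^h\le k$. Then $D=q^h\ge q^{-1}(k/2)^\gamma$. In Section~\ref{sec:graph}, use all $M=2D$ translates $s\in\{-D+1,\dots,D\}$. Each layer in $\{0,\dots,D\}$ is covered exactly $\mu=\ell^h$ times. By Observation~\ref{obs:size}, as $\Delta\to\infty$,
\[
\log|\cP_0|\le(1+o(1))\,2q^h2^h\log\Delta\le(k+o(1))\,\mu\log\Delta .
\]
By \eqref{eq:density}, $n_0\le(\Delta^\mu)^{k-1+o(1)}$. Take $\Delta=\lfloor n^{1/(\mu(k-1/2))}\rfloor$. Then $n_0\le n$ for large $n$, and \eqref{eq:paths} gives $|\cP|=\Omega(n^{1+1/(k-1/2)})$. Since $D$ is a constant, Lemma~\ref{lem:consequence} applies.

(2) Let $h$ be the largest integer with $(2q/\ell)^h\le\log n/(\log\log n)^3$. Then $h=O(\log\log n)$ and $D=(\log n)^{\gamma-o(1)}$. Choose $M=\lceil2(q/\ell)^h\ln(D+2)\rceil$ translates independently and uniformly from $\{-D+1,\dots,D\}$. A given layer is uncovered with probability at most $\exp(-M\ell^h/(2D))\le1/(D+2)$. So some choice covers all $D+1$ layers, and we may take $\mu=1$.

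Let $\Delta=\lceil\log^bn\rceil$ for a constant $b$. By Observation~\ref{obs:size},
\[
\log|\cP_0|=O(M2^h\log\Delta)=O\big((2q/\ell)^h(\log\log n)^2\big)=o(\log n),
\]
so $n_0\le n$ for large $n$. If $b$ is large enough, \eqref{eq:paths} shows that $|\cP|/(2D)$ exceeds the given size bound, and Lemma~\ref{lem:consequence} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower} and of the lower bound in Corollary~\ref{cor:linear}]
Let $m=\lceil\log(1/\eps)\rceil\ge8$. Then $2\eps m^2<4m^2/2^m\le1$, so $g=\lfloor1/(2\eps m^2)\rfloor$ is positive. Set $q=gm$ and $\ell=g(m-1)$. We have
\[
\frac1{4\eps m}\le q\le\frac1{2\eps m},\qquad \eta=\frac1{m(\ell-1)}\ge\frac1{mq}\ge2\eps .
\]
Also $\log(2q/\ell)=1+\log\frac m{m-1}\le1+\frac2m$ and $\log q\le m$. Hence $\log q-2\le\gamma\le\log q$. Since $m\le\frac98\log(1/\eps)$,
\[
2^\gamma\ge\frac1{16\,\eps m}\ge\frac1{18\,\eps\log(1/\eps)} .
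\]
Part 1 of Theorem~\ref{thm:general} now gives $\beta\ge\eps q^{-2}k^\gamma\ge\eps^3(2^\gamma)^{\log k}$. Part 2 gives the lower bound in the corollary, because $\log18<5$.
\end{proof}

\section{The Upper Bound}

\subsection{Setup and notation}

We recall the emulator of Thorup and Zwick \cite{TZ}. Let $h=\lfloor\log k\rfloor\ge1$ and $\nu=1/(2^{h+1}-1)\le1/k$. Start from $V_0=V$. For $0\le i<h$, form $V_{i+1}$ by keeping each vertex of $V_i$ independently with probability $n^{-2^i\nu}$. Let $V_{h+1}=\emptyset$.

Write $\rho_i(x)=\dist_G(x,V_i)$, which may be infinite. When it is finite, let $p_i(x)$ be a closest vertex of $V_i$. The graph $H$ contains all pairs $\{x,p_i(x)\}$, and all pairs $\{x,y\}\subseteq V_i$ with $\dist_G(x,y)<\rho_{i+1}(x)$. Each pair is weighted by its distance in $G$.

For $i<h$, the set $V_i$ has expected size $n^{1-(2^i-1)\nu}$, and each of its vertices contributes at most $n^{2^i\nu}$ pairs of the second kind in expectation. Also $\mathbb E|V_h|^2=O(n^{1+\nu})$. We may therefore fix an outcome with $O(hn^{1+1/k})$ edges.

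\begin{observation}[Jumps]\label{obs:jump}
If $\rho_i(x),\rho_i(y)\le r$ and $\dist_G(x,y)+3r<\rho_{i+1}(x)$, then $H$ has an $x$--$y$ path with at most three edges and length at most $\dist_G(x,y)+4r$.
\end{observation}

\begin{proof}
We have $\dist_G(p_i(x),p_i(y))\le\dist_G(x,y)+2r<\rho_{i+1}(x)-r\le\rho_{i+1}(p_i(x))$. So $H$ contains the walk $x,p_i(x),p_i(y),y$, with repeated vertices omitted.
\end{proof}

\subsection{Segmenting a shortest path}

Fix a shortest path $P$ of length $d>0$ and identify it with $[0,d]$. Extend each $\rho_i$ linearly along the edges of $P$. It is then $1$-Lipschitz or identically infinite. Given $\lambda\ge7$ and $r>0$, set $r_0=0$ and $r_i=r\lambda^{i-1}$ for $i\ge1$.

A \emph{call of level $i$} receives a run $I$ of consecutive vertices of $P$, all with $\rho_{i+1}>r_{i+1}$. It connects the first vertex of $I$ to the last as follows.
\begin{enumerate}
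\item Cut $I$ into \emph{blocks} from left to right. The block that starts at $x$ contains all vertices of $I$ in $[x,x+\rho_{i+1}(x)/4]$.
\item If a block has vertices with $\rho_i\le r_i$, jump from the first such vertex $y$ to the last such vertex $y'$, using Observation~\ref{obs:jump}.
\item The part of the block not spanned by a jump consists of at most two runs, on which $\rho_i>r_i$. Handle each by a call of level $i-1$.
\item Join consecutive pieces by the edges of $P$ between them. Call these edges \emph{links of level $i$}.
\end{enumerate}
The jump is valid. Indeed, for $\rho=\rho_{i+1}(x)<\infty$ we have $\dist_G(y,y')+3r_i<\rho/4+\rho/2\le\rho_{i+1}(y)$, and for $\rho=\infty$ there is nothing to check. At level $0$ every vertex has $\rho_0=r_0$, so the recursion stops.

We start with a call of level $h$ on all of $P$. Let $N_i$ be the total number of blocks of level $i$, and put
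\[
X=\sum_{i=1}^hr_iN_i .
\]
Each block accounts for at most one jump and three links. So we obtain a walk in $P\cup H$ between the ends of $P$, of length at most $d+4X$ and with at most $6\sum_{i=0}^hN_i$ edges.

\begin{claim}\label{clm:blocks}
We have $N_h=1$. For $0\le i<h$ we have $N_i\le2N_{i+1}+F_i$, where
\[
F_i=5\int_0^d\frac{\mathbf 1[\rho_{i+1}(z)\ge\frac34r_{i+1}]}{\rho_{i+1}(z)}\,dz .
\]
\end{claim}

\begin{proof}
The first assertion holds because $\rho_{h+1}=\infty$. There are at most $2N_{i+1}$ calls of level $i$, and each has one last block. Any other block starts at a vertex $x$ with $r_{i+1}<\rho:=\rho_{i+1}(x)<\infty$, and the next block starts beyond $x+\rho/4$. The intervals $[x,x+\rho/4]$ of these blocks are therefore disjoint and contained in $[0,d]$. On each of them $\frac34\rho\le\rho_{i+1}\le\frac54\rho$, so each contributes at least $1$ to $F_i$.
\end{proof}

\begin{lemma}[Choosing the scale]\label{lem:scale}
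For every $\sigma>0$ there is a choice of $r\ge\sigma$ for which
\[
X\le 20d/\lambda+\tfrac32(2\lambda)^{h-1}\sigma .
\]
\end{lemma}

\begin{proof}
By Claim~\ref{clm:blocks}, $X\le r_h+\sum_{i=1}^{h-1}r_iF_i+\frac2\lambda X$. Hence $X\le\frac32\big(r_h+\sum_{i=1}^{h-1}r_iF_i\big)$.

Let $r$ range over the $h$ values $\sigma,2\sigma,\dots,2^{h-1}\sigma$. Fix $1\le i<h$ and a point $z$. The indicator in $F_i$ equals $1$ only if $r_i\le4\rho_{i+1}(z)/(3\lambda)$. The values of $r_i$ form a geometric progression with ratio $2$, so those satisfying this inequality sum to at most $8\rho_{i+1}(z)/(3\lambda)$. It follows that the sum of $r_iF_i$ over all $h$ values of $r$ is at most $40d/(3\lambda)$.

There are fewer than $h$ values of $i$. So for some $r$ we have $\sum_{i=1}^{h-1}r_iF_i\le40d/(3\lambda)$. Finally, $r_h\le(2\lambda)^{h-1}\sigma$ for every choice of $r$.
\end{proof}

\subsection{Emulators, hopsets and spanners}

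To pass from emulators to spanners of weighted graphs, we use the near-exact preservers of Elkin and Shabat, which build on those of Kogan and Parter \cite{KP}.

\begin{theorem}[\cite{ES}]\label{thm:preserver}
Fix $\eps>0$ and $k\ge1$. For every undirected weighted $n$-vertex graph and every set of $p$ vertex pairs, some subgraph with $O_{\eps,k}(p+n^{1+1/k})$ edges preserves the distances of these pairs within a factor of $1+\eps$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\lambda=560/\eps$.

\emph{Emulator.} Apply Lemma~\ref{lem:scale} with $\sigma=W:=W_{\max}(P)$. It remains to replace the links by paths in $H$. Let $\{x,y\}$ be a link of level $i$, and let $j\le i$ be the least index with $\rho_{j+1}(x)>r_{j+1}$.

If $j=0$, then $\dist_G(x,y)\le W\le r_1<\rho_1(x)$, so $\{x,y\}\in H$. Otherwise $\rho_j(x)\le r_j$ and $\rho_j(y)\le r_j+W\le2r_j$. Since $\dist_G(x,y)+6r_j\le7r_j<\rho_{j+1}(x)$, Observation~\ref{obs:jump} replaces the link at an extra cost of at most $8r_j\le8r_i$.

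The total error is thus at most
\[
4X+24X\le\eps d+42(2\lambda)^{h-1}W .
\]

\emph{Hopset.} Keep the links, and apply Lemma~\ref{lem:scale} with $\sigma=d/(\lambda(2\lambda)^{h-1})$. Then $X\le22d/\lambda$, so the walk has length at most $(1+\eps)d$. Moreover,
\[
\sum_{i=1}^hN_i\le X/\sigma\le22(2\lambda)^{h-1},\qquad N_0\le2N_1+7d/\sigma=O((2\lambda)^h).
\]
So the walk has $O((2\lambda)^h)$ edges.

\emph{Spanner.} Apply Theorem~\ref{thm:preserver} to the edges of $H$. This multiplies the length of every path in $H$ by at most $1+\eps$. Running both steps with $\eps/3$ in place of $\eps$ completes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Corollary~\ref{cor:linear}]
For emulators and hopsets, take $k=\lceil\log n\rceil$ in Theorem~\ref{thm:upper}. For spanners, let $H$ be the resulting $(1+\eps/2,\beta)$-emulator and let $L=\lceil2\beta/\eps\rceil$. Replace each edge of $H$ of weight at most $2L$ by a shortest path in $G$, and discard the other edges. This uses $n\log^{O(1)}n$ edges.

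Cut a shortest path of $G$ into pieces of length $L$ and one shorter piece. The ends of each piece are within distance $(1+\eps)L\le2L$ in $H$, so the path of $H$ between them has been kept. Each full piece has stretch at most $1+\eps$, and the last piece adds at most $\beta$ more.
\end{proof}

\section{Final Remarks and Open Problems}\label{sec:remarks}

Our bounds differ by a factor of $\log(1/\eps)$ in the base of the exponential. The loss comes from a single tradeoff: longer corridors make detours more expensive, but more translates are needed to fill them.

\begin{question}
For fixed small $\eps$, is the exponent of $k$ equal to $\log(1/\eps)+O(1)$, or is the term $\log\log(1/\eps)$ necessary?
\end{question}

\paragraph*{How small must $\eps$ be?}
Theorem~\ref{thm:general} is not limited to very small $\eps$. With $\ell=3$ we have $\gamma>1$ and $\eta=(q-3)/(2q)$, which tends to $1/2$ as $q$ grows. So for every fixed $\alpha<3/2$, the additive stretch must be at least $k^{1+\Omega(1)}$. The product creates many $4$-cycles, however, so we do not expect this construction to say anything about $\alpha\ge3$.

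\paragraph*{Do weights matter?}
The hard graph is unweighted, while Theorem~\ref{thm:upper} allows arbitrary weights and gives local error. For near-additive spanners, weights can therefore raise the exponent of $k$ by at most $\log\log(1/\eps)+O(1)$. This answers the question of \cite{Tzalik} to leading order in this regime. It does not give a general reduction from weighted to unweighted graphs.

\begin{question}
For each fixed $\alpha>1$, is the optimal exponent of $k$ exactly the same in weighted and unweighted graphs?
\end{question}

\begin{thebibliography}{ADD+93}

\bibitem[AB17]{AB} A.~Abboud and G.~Bodwin. The 4/3 additive spanner exponent is tight. \emph{J. ACM}, 64(4), 2017.

\bibitem[ABP18]{ABP} A.~Abboud, G.~Bodwin and S.~Pettie. A hierarchy of lower bounds for sublinear additive spanners. \emph{SIAM J. Comput.}, 47(6), 2018.

\bibitem[ADD+93]{ADD} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 9, 1993.

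\bibitem[Beh46]{Behrend} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 32, 1946.

\bibitem[BP20]{BP} U.~Ben-Levy and M.~Parter. New $(\alpha,\beta)$ spanners and hopsets. In \emph{SODA}, 2020.

\bibitem[CL26]{CL} S.~Chechik and G.~Lifshitz. $(\alpha,\beta)$ spanners and hybrid spanners with nearly tight bounds. In \emph{SODA}, 2026. Full version: arXiv:2609.39617.

\bibitem[Coh00]{Cohen} E.~Cohen. Polylog-time and near-linear work approximation scheme for undirected shortest paths. \emph{J. ACM}, 47(1), 2000.

\bibitem[EGN22]{EGN} M.~Elkin, Y.~Gitlitz and O.~Neiman. Almost shortest paths with near-additive error in weighted graphs. In \emph{SWAT}, 2022.

\bibitem[EN19]{EN} M.~Elkin and O.~Neiman. Linear-size hopsets with small hopbound, and constant-hopbound hopsets in RNC. In \emph{SPAA}, 2019.

\bibitem[EP04]{EP} M.~Elkin and D.~Peleg. $(1+\eps,\beta)$-spanner constructions for general graphs. \emph{SIAM J. Comput.}, 33(3), 2004.

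\bibitem[ES23]{ES} M.~Elkin and I.~Shabat. Path-reporting distance oracles with logarithmic stretch and size $O(n\log\log n)$. In \emph{FOCS}, 2023.

\bibitem[HP19]{HP} S.-E. Huang and S.~Pettie. Thorup--Zwick emulators are universally optimal hopsets. \emph{Inform. Process. Lett.}, 142, 2019.

\bibitem[KP22]{KP} S.~Kogan and M.~Parter. Having hope in hops: new spanners, preservers and lower bounds for hopsets. In \emph{FOCS}, 2022.

\bibitem[NS22]{NS} O.~Neiman and I.~Shabat. A unified framework for hopsets. In \emph{ESA}, 2022.

\bibitem[TZ06]{TZ} M.~Thorup and U.~Zwick. Spanners and emulators with sublinear distance errors. In \emph{SODA}, 2006.

\bibitem[Tza26]{Tzalik} E.~Tzalik. Greedy completion for weighted $(\alpha,\beta)$-spanners. arXiv:2603.17047, 2026.

\bibitem[Woo06]{Woodruff} D.~P. Woodruff. Lower bounds for additive spanners, emulators, and more. In \emph{FOCS}, 2006.

\end{thebibliography}

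\end{document}
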